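\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{lemma}{{\sc Lemma}}[section]
\newtheorem{proposition}[lemma]{{\sc Proposition}}
\newtheorem{theorem}[lemma]{{\sc Theorem}}
\newtheorem{remark}[lemma]{{\sc Remark}}
\numberwithin{equation}{section}

\def\Gg{{\mathfrak g}}
\def\Gh{{\mathfrak h}}
\def\Gm{{\mathfrak m}}
\def\Gu{{\mathfrak u}}
\def\BA{{\mathbf A}}
\def\BF{{\mathbf F}}
\def\BQ{{\mathbf Q}}
\def\BZ{{\mathbf Z}}
\def\CC{{\mathcal C}}
\def\CF{{\mathcal F}}
\def\CK{{\mathcal K}}
\def\CQ{{\mathcal Q}}
\def\RH{{\mathrm H}}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\tr}{tr}

\begin{document}
\title[Finite generation of cohomology for quantum groups]
{Finite generation of cohomology for quantum groups at roots of unity}
\author{Claude}
\date{Autonomous unpublished manuscript}

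\begin{abstract}
We prove that every finite quantum subgroup of a simple quantum group at an odd root of unity has finitely generated cohomology, provided that the characteristic is good and, in type $G_2$, that the order is prime to $3$. This includes all Frobenius--Lusztig kernels. The result is deduced from a quantum analogue of the theorem of Touz\'e and van der Kallen.
\end{abstract}
\maketitle

\section{Introduction}
Let $G$ be a split connected reductive group over a field $K$. Suppose that $G$ acts on a finitely generated commutative $K$-algebra $A$, and compatibly on a finitely generated $A$-module $M$. Touz\'e and van der Kallen \cite{TK} proved that $\RH^\bullet(G,A)$ is a finitely generated algebra and that $\RH^\bullet(G,M)$ is a finitely generated module over it. Taking for $A$ the coordinate algebra of $\Gamma\backslash G$, where $\Gamma$ is a finite subgroup scheme, one recovers the theorem of Friedlander and Suslin \cite{FS}. It says that the group algebra $D$ of $\Gamma$ has the following property.
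\begin{equation}\label{eq:fg}
\parbox{0.82\textwidth}{The algebra $\RH^\bullet(D,K)$ is finitely generated, and $\RH^\bullet(D,M)$ is a finitely generated module over it for every finite-dimensional $D$-module $M$.}
\end{equation}
A conjecture of Etingof and Ostrik \cite{EO} predicts \eqref{eq:fg} for all finite-dimensional Hopf algebras.

Now let $\zeta\in K^\times$ have finite order $\ell$, and let $O_{K,\zeta}(G)$ be the quantized coordinate algebra. By a \emph{finite quantum subgroup} we mean a finite-dimensional Hopf algebra $D$ whose dual is a quotient Hopf algebra of $O_{K,\zeta}(G)$. Every finite-dimensional Hopf subalgebra of Lusztig's quantized enveloping algebra is an example. The basic one is the small quantum group $\Gu$. In characteristic $p>0$ it is the term $r=0$ of the sequence of Frobenius--Lusztig kernels, of dimension $(p^r\ell)^{\dim G}$, which are the quantum analogues of the Frobenius kernels of $G$.

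In characteristic zero, \eqref{eq:fg} is known for $\Gu$ by \cite{GK}, \cite{BNPP}, \cite{MPSW}. The Frobenius--Lusztig kernels were studied by Drupieski \cite{Dr}. He obtained finite generation for their Borel and nilpotent parts, and for the kernel with $r=1$ in types $A$ and $D$ under restrictions on $p$ and $\ell$. To our knowledge, the question for the full kernels has otherwise remained open for $r\geqq1$.

We prove \eqref{eq:fg} for \emph{all} finite quantum subgroups when $G$ is simple and simply connected, $\ell>1$ is odd and prime to $3$ in type $G_2$, and the characteristic is zero or good (Theorem \ref{thm:finite}). Thus all types and all $r$ are covered. Neither $\ell$ nor $p$ has to exceed the Coxeter number, and in type $A$ the field is arbitrary. We derive this from a quantum version of the theorem of Touz\'e and van der Kallen (Theorem \ref{thm:main}). Bad primes and even $\ell$ are not treated here.

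The plan comes from Tanisaki's paper \cite{T} on quantized flag manifolds. There a generation property at a root of unity is reduced to a classical theorem by means of the quantum Frobenius homomorphism, together with a comparison map which is not multiplicative but preserves enough of the module structure. In our problem the Frobenius homomorphism expresses the cohomology of the quantum group as the hypercohomology of $G$ with coefficients in the derived $\Gu$-invariants. The cohomology of $\Gu$ is finite over a polynomial ring, so \cite{TK} applies to the second page of the resulting spectral sequence. In characteristic $p$ the difficulty is to control the differentials. We do this by letting the polynomial ring act on a complex. The De Concini--Kac algebra supplies such a complex, but the quantum group acts on it and $G$ does not. We return to $G$ by a functor built from the Steinberg module. It is not monoidal, but it is exact and linear over the representations of $G$, and this suffices.

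Several ingredients are borrowed. The operators attached to a central regular sequence go back to Shamash, Gulliksen and Eisenbud, and we use the form given by Avramov and Buchweitz \cite{AB}. They were applied to quantum groups in \cite{ABG}, and equivariantly to Drinfeld doubles in \cite{FN}, \cite{N}. The Steinberg functor is a form of the Frobenius contraction \cite{GrK}. The idea of using a Frobenius splitting to descend a structure which exists after Frobenius pull-back is taken from Petrov's work on de Rham complexes \cite{P}.

\section{Quantized enveloping algebras}
\subsection{}\label{ss:hyp}
Let $(X,\Delta,Y,\Delta^\vee)$ be the root datum of $G$ with respect to a split maximal torus $H$, and let $\Gg$ be the Lie algebra of $G$. We write $\{\alpha_i\}_{i\in I}$ for the simple roots, $N$ for the number of positive roots, and $\rho$ for half their sum. Fix a positive definite symmetric form $(\;,\;):X\times X\to\BZ$, invariant under the Weyl group, such that $d_\alpha=(\alpha,\alpha)/2$ is an integer for every root $\alpha$. The form embeds $X$ into $Y$, sending $\alpha$ to $d_\alpha\alpha^\vee$.

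Except in the statement and the proof of Theorem \ref{thm:finite}, we make the following assumptions.
\begin{itemize}
\item[(a)] The order $\ell$ of $\zeta$ is odd, greater than $1$, and prime to $[Y:X]$ and to all $d_\alpha$.
\item[(b)] There is a finite-dimensional representation $\varrho$ of $G$ whose trace form $\tr(d\varrho(x)d\varrho(y))$ on $\Gg$ is non-degenerate.
\end{itemize}
The characteristic of $K$ does not divide $\ell$. By (a), $\ell$ is prime to $3$ if there is a component of type $G_2$.

\subsection{}
Put $\BF=\BQ(q)$ and $q_i=q^{d_{\alpha_i}}$. Let $U_\BF$ be the quantized enveloping algebra with generators $k_y$ $(y\in Y)$, $e_i$, $f_i$ $(i\in I)$, as in \cite[2.4]{T}. With $k_i=k_{\alpha_i}$, its comultiplication is
\[
k_y\mapsto k_y\otimes k_y,\qquad e_i\mapsto e_i\otimes1+k_i\otimes e_i,\qquad
f_i\mapsto f_i\otimes k_i^{-1}+1\otimes f_i.
\]
We denote the antipode by $S$ and the counit by $\varepsilon$, and put $\ad(x)z=\sum x_{(1)}zS(x_{(2)})$. For $\lambda\in X$ the character $\chi_\lambda$ of the Cartan part is defined by $\chi_\lambda(k_y)=q^{\langle\lambda,y\rangle}$.

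Let $\BA$ be the localization of $\BZ[q,q^{-1}]$ at the kernel of the map to $K$ sending $q$ to $\zeta$. Let $U_\BA$ be the Lusztig form of \cite[2.5]{T} with scalars extended to $\BA$, and let $U_\BA(\Gh)$ be its Cartan part. Put
\[
U=K\otimes_\BA U_\BA,\qquad U(\Gh)=K\otimes_\BA U_\BA(\Gh).
\]
By \cite[Lemma 2.3]{T} the characters $\chi_\lambda$ of $U(\Gh)$ are linearly independent and separate its elements. In particular $k_{\ell y}=1$ in $U$.

Choose a reduced expression $s_{i_1}\cdots s_{i_N}$ of the longest element. Put $w_j=s_{i_1}\cdots s_{i_j}$ and $\beta_j=w_{j-1}\alpha_{i_j}$. The braid group action of \cite[Chapter 8]{J} gives root vectors $e_{\beta_j}=T_{w_{j-1}}e_{i_j}$ and $f_{\beta_j}=T_{w_{j-1}}f_{i_j}$. For $b\in\BZ_{\geqq0}^N$ write
\[
e^b=e_{\beta_N}^{b_N}\cdots e_{\beta_1}^{b_1},\qquad
e^{(b)}=e_{\beta_N}^{(b_N)}\cdots e_{\beta_1}^{(b_1)},\qquad
|b|=\sum_jb_j\beta_j,
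\]
and define $f^b$, $f^{(b)}$ in the same way. Then $U_\BA=\bigoplus_{a,b}f^{(a)}U_\BA(\Gh)e^{(b)}$ (see \cite{L1}).

Let $\overline U$ be the distribution algebra of $G$. Bars will distinguish its root vectors and the characters of its Cartan part. The quantum Frobenius homomorphism is a surjective homomorphism of Hopf algebras $\CF:U\to\overline U$, compatible with the triangular decompositions, such that
\begin{equation}\label{eq:Fr}
\overline\chi_\lambda\circ\CF=\chi_{\ell\lambda},\qquad
\CF(e_\beta^{(n)})=
\begin{cases}\pm\overline e_\beta^{(n/\ell)}&(\ell\mid n),\\0&(\ell\nmid n),\end{cases}
\end{equation}
and likewise for $f_\beta^{(n)}$ (see \cite[\S8]{L1}, \cite[Chapter 35]{L2}).

\subsection{}
Let $\CQ_\BF$ be the subalgebra of $U_\BF$ generated by $e_i$, $f_ik_i$ and $k_{2\lambda}$ $(\lambda\in X)$. It has the basis
\[
z(a,\lambda,b)=f^ak_{|a|}k_{2\lambda}e^b\qquad(a,b\in\BZ_{\geqq0}^N,\ \lambda\in X).
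\]
It is stable under $\ad(U_\BF)$, since
\[
\ad(e_i)z=e_iz-(k_izk_i^{-1})e_i,\qquad
\ad(f_i)z=(f_ik_i)(k_i^{-1}zk_i)-z(f_ik_i).
\]
Let $\CQ_\BA\subset U_\BA$ be the $\BA$-span of this basis, and put $\CQ=K\otimes_\BA\CQ_\BA$. This is the even part of the De Concini--Kac algebra (compare \cite{T2}, \cite{LTV}). The next two lemmas are familiar over the complex numbers. We explain why they hold over $K$.

\begin{lemma}\label{lem:DK}
\begin{itemize}
\item[(i)] $\CQ_\BA$ is a subalgebra of $U_\BA$. The algebra $\CQ$ is noetherian and has finite global dimension.
\item[(ii)] The elements $x_\beta=e_\beta^\ell$, $y_\beta=f_\beta^\ell k_{\ell\beta}$ and $k_{2\ell\lambda}$ are central in $\CQ$. They generate a polynomial ring $Z$ in the $2N$ variables $x_\beta,y_\beta$ over the group algebra of $2\ell X$, and $\CQ$ is a free $Z$-module of finite rank.
\item[(iii)] Let $\Gm=Z\cap\ker\varepsilon$. The natural map $\pi:\CQ\to U$ has kernel $J=\Gm\CQ$. Its image is the Hopf subalgebra $\Gu$ generated by all $e_i,f_i,k_y$.
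\end{itemize}
\end{lemma}
\begin{proof}
The elements $q_i-q_i^{-1}$ are units of $\BA$. By the orthogonality of the PBW bases \cite[8.29]{J}, the $\BA$-span of the $e^b$ is therefore dual to the $\BA$-span of the $f^{(a)}$ under the Drinfeld pairing. Since $U_\BA$ is a Hopf algebra, this span is closed under multiplication. The same holds with $e$ and $f$ exchanged.

The quantum factorials in the formulas for $T_i(e_j)$ and $T_i(f_j)$ are units by (a). So all root vectors lie in the $\BA$-algebra generated by $e_i,f_i,k_y$. It follows that this algebra has the basis $f^ak_ye^b$. Its intersection with $\CQ_\BF$ is $\CQ_\BA$.

In particular the straightening relations between root vectors have coefficients in $\BA$. The filtration of De Concini and Kac \cite[1.7]{DK} is thus defined on $\CQ$. Its associated graded algebra is a skew polynomial ring in $2N$ variables, commuting up to scalars, over the group algebra of $2X$. This proves (i).

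The centrality in (ii) holds at a complex primitive $\ell$-th root of unity by \cite[3.1]{DK}. As $\CQ_\BA$ is free, it holds modulo the $\ell$-th cyclotomic polynomial, and hence over $K$. The rest of (ii) follows from the basis $z(a,\lambda,b)$. A $Z$-basis is obtained by taking all exponents less than $\ell$ and letting $\lambda$ run through representatives of $X/\ell X$.

We have $\pi(x_\beta)=\pi(y_\beta)=0$ and $\pi(k_{2\ell\lambda})=1$. By (a), the map $X/\ell X\to Y/\ell Y$ sending $\lambda$ to $2\lambda$ is bijective. Hence $\pi$ maps the above $Z$-basis to a $K$-basis of $\Gu$, which gives (iii).
\end{proof}

We use the Rosso form $\langle\;,\;\rangle:U_\BF\times\CQ_\BF\to\BF$ of \cite[6.18--6.20]{J}, whose construction is unaffected by our larger Cartan part. It satisfies
\begin{equation}\label{eq:inv}
\langle\ad(x)y,z\rangle=\langle y,\ad(Sx)z\rangle.
\end{equation}
By \cite[8.29]{J}, for $h$ in the Cartan part we have
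\begin{equation}\label{eq:Rosso}
\langle f^{(a)}k_{|a|}he^{(b)},\,z(b',-\eta,a')\rangle
=\delta_{a,a'}\delta_{b,b'}\,\kappa_{a,b}\,\chi_\eta(h).
\end{equation}
Here $\kappa_{0,0}=1$, and each $\kappa_{a,b}$ is, up to sign, a product of integral powers of $q$ and of the $q_i-q_i^{-1}$. So $\kappa_{a,b}\in\BA^\times$.

\begin{lemma}\label{lem:ad}
The lattice $\CQ_\BA$ is stable under $\ad(U_\BA)$. Thus $\CQ$ is a $U$-module algebra and $\pi$ is $U$-linear. The Rosso form specializes to an invariant pairing $U\times\CQ\to K$ which embeds $\CQ$ into $U^*$.
\end{lemma}
\begin{proof}
For distinct $\eta_1,\dots,\eta_n\in X$ the map $(\chi_{\eta_j})_j:U_\BA(\Gh)\to\BA^n$ is surjective, by linear independence over $K$ and Nakayama's lemma. Hence \eqref{eq:Rosso} gives
\[
\CQ_\BA=\{z\in\CQ_\BF\mid\langle U_\BA,z\rangle\subset\BA\}.
\]
The right side is stable under $\ad(U_\BA)$ by \eqref{eq:inv}. The last assertion follows from \eqref{eq:Rosso} and the same linear independence.
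\end{proof}

\section{Representations}
\subsection{}
Let $\CC$ be the category of integrable $U$-modules. Its objects are direct sums of weight spaces for the characters $\chi_\lambda$, and each vector is killed by $e_i^{(n)}$ and $f_i^{(n)}$ for large $n$. For $M\in\CC$ put
\[
\RH^\bullet(G_\zeta,M)=\Ext^\bullet_\CC(K,M).
\]
Rational $G$-modules are the same as integrable $\overline U$-modules. The pull-back of such a module $V$ along $\CF$ is denoted by $V^{[1]}$.

\begin{lemma}\label{lem:twist}
Let $M\in\CC$, and let $V$ be a $G$-module.
\begin{itemize}
\item[(i)] The flip $M\otimes V^{[1]}\to V^{[1]}\otimes M$ is $U$-linear.
\item[(ii)] The space $M^\Gu$ of $\Gu$-invariants is a $U$-submodule, on which $U$ acts through $\CF$.
\end{itemize}
\end{lemma}
\begin{proof}
(i) The comultiplication sends $e_i^{(n)}$ to $\sum_{r+s=n}q_i^{rs}e_i^{(r)}k_i^s\otimes e_i^{(s)}$. On $V^{[1]}$ only divided powers of order divisible by $\ell$ act non-trivially, and $k_i$ acts as $1$. Also $k_i^\ell=1$ on $M$. So $e_i^{(n)}$ acts as $\sum e_i^{(r)}\otimes e_i^{(s)}$ on both tensor products. The case of $f_i^{(n)}$ is similar, and the flip preserves weights.

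(ii) By Lemma \ref{lem:ad}, $\Gu$ is stable under $\ad(U)$. The identity
\[
yx=\sum x_{(2)}\bigl(\ad(S^{-1}x_{(1)})y\bigr)\qquad(y\in\Gu,\ x\in U)
\]
shows that $M^\Gu$ is a submodule. Its weights lie in $\ell X$. It is killed by $e_\beta^{(n)}$ and $f_\beta^{(n)}$ for $\ell\nmid n$, because these are multiples of $e_\beta^{(n-1)}e_\beta$ and $f_\beta^{(n-1)}f_\beta$. By \eqref{eq:Fr} and the PBW bases, it is killed by $\ker\CF$.
\end{proof}

We regard $M^\Gu$ as a $G$-module. The functor $M\mapsto M^\Gu$ is right adjoint to the exact functor $V\mapsto V^{[1]}$, so it preserves injective objects.

\subsection{}
Let $\mathrm{St}$ be the Weyl module with highest weight $\lambda=(\ell-1)\rho$. By Weyl's formula its dimension is $\ell^N$. Put $E=\mathrm{St}\otimes\mathrm{St}^*$. The coevaluation is an embedding $K\to E$ in $\CC$. The following property of the Steinberg module is well known. We include a proof valid over every field.

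\begin{lemma}\label{lem:St}
We have $E^\Gu=K$, and $\RH^j(\Gu,M\otimes E)=0$ for all $M\in\CC$ and $j>0$.
\end{lemma}
\begin{proof}
Let $\Gu^+$ and $\Gu^-$ be the subalgebras of $\Gu$ generated by the $e_i$ and by the $f_i$. They are local of dimension $\ell^N$. The filtration used in Lemma \ref{lem:DK} shows that the socle of $\Gu^\pm$ is one-dimensional. It is the weight space of weight $\pm2(\ell-1)\rho$.

Let $v$ be a highest weight vector of $\mathrm{St}$, and put $v_j=T_{w_j}v$. Up to non-zero scalars we have $T_iv=f_i^{(\ell-1)}v$ and $v=e_i^{(\ell-1)}T_iv$. Applying $T_{w_{j-1}}$ gives, again up to non-zero scalars,
\[
v_j=f_{\beta_j}^{(\ell-1)}v_{j-1},\qquad v_{j-1}=e_{\beta_j}^{(\ell-1)}v_j.
\]
So the socle of $\Gu^-$ does not kill $v$, and the socle of $\Gu^+$ does not kill $v_N$. Comparing dimensions, we see that $\mathrm{St}$ is free over $\Gu^-$ on $v$ and free over $\Gu^+$ on $v_N$.

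Let $\Gu^{\geqq0}$ be the Hopf subalgebra generated by $\Gu^+$ and the $k_y$. The first freeness statement shows that $\mathrm{St}$ is induced from the character $K_\lambda$ of $\Gu^{\geqq0}$. The second shows that $\mathrm{St}$ is projective over $\Gu^{\geqq0}$, since the $k_y$ form a group of order invertible in $K$. Hence $M\otimes\mathrm{St}$ is projective, and so injective, over $\Gu^{\geqq0}$. Now
\[
\RH^j(\Gu,M\otimes E)=\Ext^j_\Gu(\mathrm{St},M\otimes\mathrm{St})
=\Ext^j_{\Gu^{\geqq0}}(K_\lambda,M\otimes\mathrm{St})
\]
vanishes for $j>0$. For $j=0$ and $M=K$ it embeds into the $\Gu^+$-socle of $\mathrm{St}$, which is a line.
\end{proof}

For $M\in\CC$ define a $G$-module by
\[
M^\flat=(M\otimes E)^\Gu.
\]

\begin{proposition}\label{prop:flat}
\begin{itemize}
\item[(i)] The functor $M\mapsto M^\flat$ is exact.
\item[(ii)] For a $G$-module $V$ we have natural isomorphisms
\[
(V^{[1]}\otimes M)^\flat=V\otimes M^\flat,\qquad(V^{[1]})^\flat=V.
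\]
\item[(iii)] If $M$ is injective in $\CC$, then $\RH^j(\Gu,M)=0$ for $j>0$.
\end{itemize}
\end{proposition}
\begin{proof}
Parts (i) and (ii) follow from Lemma \ref{lem:St}, since $\Gu$ acts trivially on $V^{[1]}$. An injective $M$ is a direct summand of $M\otimes E$, which gives (iii).
\end{proof}

\section{Coordinate algebras}
\subsection{}
Let $O=O_{K,\zeta}(G)\subset U^*$ be the Hopf algebra spanned by the matrix coefficients of the finite-dimensional objects of $\CC$. The category $\CC$ is equivalent to that of right $O$-comodules \cite[\S4]{T}. The transpose of $\CF$ identifies the coordinate algebra $\overline O$ of $G$ with a Hopf subalgebra of $O$.

\begin{lemma}\label{lem:O}
The subalgebra $\overline O$ is central, and $O$ is a finitely generated faithfully flat $\overline O$-module.
\end{lemma}
\begin{proof}
Centrality follows from Lemma \ref{lem:twist} (i). If $c\in O^\Gu$, then the coproduct of $c$ lies in $O\otimes\overline O$ by Lemma \ref{lem:twist} (ii). Applying $\varepsilon\otimes1$ gives $c\in\overline O$. Thus $\overline O$ is the algebra of coinvariants for a finite-dimensional quotient Hopf algebra of $O$, namely its image in $\Gu^*$. The Galois map for a quotient Hopf algebra is surjective. By \cite[Theorem 1.7]{KT}, $O$ is therefore finitely generated and projective over $\overline O$. It is faithful, hence faithfully flat.
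\end{proof}

\subsection{}
We next choose local parameters of $Z$ which span a $U$-submodule. This is the only place where (b) is used. The functions in the proof are those used by Bardsley and Richardson \cite{BR}.

\begin{proposition}\label{prop:L}
There are a $G$-module $L$ and a $U$-linear embedding $L^{[1]}\subset\CQ$ such that $L\subset\Gm$ and the map $L\to\Gm/\Gm^2$ is bijective.
\end{proposition}
\begin{proof}
Let $U$ act on $U^*$ by $(xc)(y)=c(\ad(S^{-1}x)y)$. The embedding $\CQ\subset U^*$ of Lemma \ref{lem:ad} is $U$-linear. On $\overline O\subset U^*$ this action is the pull-back along $\CF$ of the conjugation action of $G$.

Let $\varphi\in\overline O$ and $c=\varphi\circ\CF$. Since $c$ is a matrix coefficient, we can write
\[
c(f^{(a)}k_{|a|}he^{(b)})=\sum_\eta c_{a,\eta,b}\,\chi_\eta(h)\qquad(h\in U(\Gh)),
\]
with only finitely many $c_{a,\eta,b}$ non-zero. By \eqref{eq:Rosso}, $c$ is represented by the element
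\[
\Phi(\varphi)=\sum_{a,\eta,b}c_{a,\eta,b}\,\kappa_{a,b}^{-1}\,z(b,-\eta,a)
\]
of $\CQ$. Thus $\Phi:\overline O^{[1]}\to\CQ$ is $U$-linear.

By \eqref{eq:Fr}, $c_{a,\eta,b}$ vanishes unless $a$, $b$ and $\eta$ are all divisible by $\ell$. Hence $\Phi(\varphi)\in Z$. Let $\theta$ be the isomorphism from the coordinate algebra of $H$ onto the group algebra of $2\ell X$ which sends the character $\eta$ to $k_{-2\ell\eta}$. Discarding the terms of degree at least two in $x_\beta,y_\beta$, we find
\[
\Phi(\varphi)\equiv\theta(\varphi|_H)+\sum_{\beta>0}
\bigl(u_\beta\,\varphi(\overline f_\beta)\,x_\beta+u'_\beta\,\varphi(\overline e_\beta)\,y_\beta\bigr)
\pmod{\Gm^2},
\]
where $u_\beta,u'_\beta\in K^\times$ do not depend on $\varphi$. So, if $\overline\Gm$ is the ideal of the identity of $G$, then $\Phi$ induces an isomorphism $\overline\Gm/\overline\Gm^2\to\Gm/\Gm^2$.

Let $L\subset\overline\Gm$ consist of the functions
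\[
g\mapsto\tr\bigl(d\varrho(x)(\varrho(g)-1)\bigr)\qquad(x\in\Gg).
\]
It is stable under conjugation, and by (b) it maps bijectively onto $\overline\Gm/\overline\Gm^2=\Gg^*$. The restriction of $\Phi$ to $L$ is the required embedding.
\end{proof}

Fix a basis $z_1,\dots,z_d$ of $L$, and let $t_1,\dots,t_d$ be the dual basis. Put $\Sigma=\Sym(L^*)$. This is a $G$-algebra, which we grade by $\deg t_i=2$.

\section{Cohomology of the small quantum group}
\subsection{}
Let $B$ be the bar resolution of the trivial $\CQ$-module $K$. Thus $B_j=\CQ^{\otimes(j+1)}$, and
\begin{align*}
\partial(x_0\otimes\dots\otimes x_j)={}&\sum_{i=0}^{j-1}(-1)^ix_0\otimes\dots\otimes x_ix_{i+1}\otimes\dots\otimes x_j\\
&+(-1)^j\varepsilon(x_j)\,x_0\otimes\dots\otimes x_{j-1}.
\end{align*}
It is a complex of $U$-modules for the diagonal action. For $z\in L$ define a $\CQ$-linear map $h_z:B_j\to B_{j+1}$ by
\[
h_z(x_0\otimes\dots\otimes x_j)=\sum_{i=0}^j(-1)^ix_0\otimes\dots\otimes x_i\otimes z\otimes x_{i+1}\otimes\dots\otimes x_j.
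\]
Since $z$ is central and $\varepsilon(z)=0$, cancellation of terms in pairs gives
\begin{equation}\label{eq:h}
\partial h_z+h_z\partial=z,\qquad h_z^2=0.
\end{equation}
The map $B_j\otimes L^{[1]}\to B_{j+1}$ sending $b\otimes z$ to $h_zb$ is $U$-linear. Indeed, it is a sum of flips of $L^{[1]}$ past tensor factors, followed by the inclusion $L^{[1]}\subset\CQ$. Lemma \ref{lem:twist} (i) applies to these flips, because its proof uses only the weight decomposition of the other factor.

\subsection{}
Let $M\in\CC$. We view $M$ as a $\CQ$-module through $\pi$, so that the action map $\CQ\otimes M\to M$ is $U$-linear. Let $U$ act on $\Hom_K(B_j,M)$ by
\[
(xc)(b)=\sum x_{(2)}\,c(S^{-1}(x_{(1)})b).
\]
If $c$ is $\CQ$-linear and $z\in\CQ$, then
\[
(xc)(zb)=\sum\bigl(\ad(x_{(3)}S^{-1}x_{(2)})z\bigr)\,x_{(4)}\,c(S^{-1}(x_{(1)})b)=z\,(xc)(b).
\]
So $\Hom_\CQ(B_j,M)=\Hom_K(\CQ^{\otimes j},M)$ is a $U$-submodule.

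This module need not be integrable, and we pass to a smaller one. The ideal $J=\ker\pi$ is $U$-stable, and so are its powers. Each $\CQ_n=\CQ/J^n$ is a finite-dimensional $U$-module with a weight decomposition, hence belongs to $\CC$. Put
\[
C^j(M)=\bigcup_n\Hom_K(\CQ_n^{\otimes j},M)\subset\Hom_\CQ(B_j,M).
\]
This is an object of $\CC$ which depends exactly on $M$. The space $C(M)=\bigoplus_jC^j(M)$ is stable under the transposes $\partial^*$ and $h_z^*$.

\begin{lemma}\label{lem:AR}
The inclusion $C(M)\subset\Hom_\CQ(B,M)$ is a quasi-isomorphism.
\end{lemma}
\begin{proof}
Both complexes are defined, and are exact functors of $M$, for all $\CQ$-modules $M$ in which each element is killed by a power of $J$. The ideal $J$ is generated by central elements of a noetherian ring. By the Artin--Rees lemma, the injective hull of such a module is again of this kind. We may therefore assume that $M$ is injective over $\CQ$.

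The annihilator $M_n$ of $J^n$ in $M$ is then injective over $\CQ_n$. The complex $C(M)$ is the union of the bar complexes computing $\Ext^\bullet_{\CQ_n}(K,M_n)$. So both complexes have cohomology $\Hom_\CQ(K,M)$, concentrated in degree zero.
\end{proof}

Define
\[
\CK(M)=\Sigma^{[1]}\otimes C(M),\qquad
\delta=1\otimes\partial^*+\sum_{i=1}^dt_i\otimes h_{z_i}^*.
\]
The operator $\delta$ has degree one. As $L$ kills $M$, \eqref{eq:h} gives $\delta^2=0$. The second summand of $\delta$ is built from the transpose
\[
C^{j+1}(M)\to(L^*)^{[1]}\otimes C^j(M)
\]
of the $U$-linear map $B_j\otimes L^{[1]}\to B_{j+1}$. Hence $\CK(M)$ is a complex in $\CC$, concentrated in non-negative degrees. Multiplication by $\Sigma$ commutes with $\delta$. We have $\CK^0(M)=M$, and the cocycles of degree zero form $M^\Gu$.

\begin{proposition}\label{prop:K}
We have $\RH^j(\CK(M))\cong\RH^j(\Gu,M)$ for all $j$. In particular, if $M$ is injective in $\CC$, then $(M^\Gu)^{[1]}\to\CK(M)$ is a quasi-isomorphism.
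\end{proposition}
\begin{proof}
Filter by the degree in $\Sigma$. This filtration is finite in each total degree. By Lemma \ref{lem:AR} we may thus replace $C(M)$ by $\Hom_\CQ(B,M)$. The resulting complex is $\Hom_\Gu(P,M)$, where
\[
P=\Sigma^\vee\otimes\overline B,\qquad\overline B=\Gu\otimes_\CQ B=K\otimes_ZB.
\]
Here $\Sigma^\vee$ is the graded dual of $\Sigma$, and the differential of $P$ is $1\otimes\partial+\sum_it_i^*\otimes h_{z_i}$. The terms of $P$ are free over $\Gu$, and $\RH_0(P)$ is the trivial module. We show that the higher homology of $P$ vanishes.

By \eqref{eq:h}, the rule
\[
z_{i_1}\wedge\dots\wedge z_{i_k}\mapsto h_{z_{i_1}}\cdots h_{z_{i_k}}(1)
\]
defines a $Z$-linear chain map from the Koszul complex $Z\otimes\bigwedge L$ to $B$. Both complexes consist of free $Z$-modules. After localization at $\Gm$ both are resolutions of $K$, because $z_1,\dots,z_d$ is a regular system of parameters of $Z_\Gm$. Tensoring with $K$ over $Z$, we obtain a quasi-isomorphism $\bigwedge L\to\overline B$, where $\bigwedge L$ has zero differential. It carries exterior multiplication by $z$ to $h_z$.

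Filtering once more, we see that $P$ is quasi-isomorphic to $\Sigma^\vee\otimes\bigwedge L$ with differential $\sum_it_i^*\otimes(z_i\wedge\,\cdot\,)$. This is the graded dual of the Koszul resolution of $K$ over $\Sigma$, so its homology is $K$ in degree zero. The last assertion follows from Proposition \ref{prop:flat} (iii).
\end{proof}

\subsection{}
Let $A$ be a finitely generated commutative $K$-algebra on which $G$ acts rationally by automorphisms. Denote by $\CC_A$ the category of objects $M\in\CC$ equipped with an $A$-module structure for which $A^{[1]}\otimes M\to M$ is $U$-linear.

For $M\in\CC_A$ the actions of $A$ and $\Gu$ commute. So $A$ acts on $C(M)$ through the values of the cochains. By Lemma \ref{lem:twist} (i), $\CK(M)$ is then a differential graded module over $(\Sigma\otimes A)^{[1]}$ in $\CC$. By Proposition \ref{prop:flat} (ii), $\CK(M)^\flat$ is a differential graded module over $\Sigma\otimes A$ in the category of $G$-modules.

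\begin{proposition}\label{prop:finite}
If $M\in\CC_A$ is finitely generated over $A$, then $\RH^\bullet(\CK(M)^\flat)$ is finitely generated over $\Sigma\otimes A$.
\end{proposition}
\begin{proof}
By Lemma \ref{lem:DK} (i), $K$ has a finite resolution by finitely generated projective $\CQ$-modules. Hence the total space $\Ext^\bullet_\CQ(K,M)$ is a finitely generated $A$-module. The filtration of $\CK(M)$ by the degree in $\Sigma$ gives a convergent spectral sequence of $\Sigma\otimes A$-modules, with first page $\Sigma\otimes\Ext^\bullet_\CQ(K,M)$ by Lemma \ref{lem:AR}. Since $\Sigma\otimes A$ is noetherian, $\RH^\bullet(\CK(M))$ is finitely generated.

By exactness of $\flat$ we have $\RH^\bullet(\CK(M)^\flat)=\RH^\bullet(\CK(M))^\flat$. This is a submodule of the finitely generated module $\RH^\bullet(\CK(M))\otimes E$.
\end{proof}

\section{Finite generation}
\subsection{}
The forgetful functor $\CC_A\to\CC$ has the exact left adjoint $A^{[1]}\otimes\,\cdot\,$, so it preserves injective objects. Writing $A$ for the object $A^{[1]}$ of $\CC_A$, we have
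\[
\RH^\bullet(G_\zeta,M)=\Ext^\bullet_{\CC_A}(A,M)\qquad(M\in\CC_A).
\]
The Yoneda product makes $\RH^\bullet(G_\zeta,A)$ an algebra and $\RH^\bullet(G_\zeta,M)$ a right module over it. We can now state our results.

\begin{theorem}\label{thm:main}
Assume {\rm(a)} and {\rm(b)}. Let $A$ be a finitely generated commutative $G$-algebra, and let $M\in\CC_A$ be finitely generated over $A$. Then $\RH^\bullet(G_\zeta,A)$ is a finitely generated $K$-algebra, and $\RH^\bullet(G_\zeta,M)$ is a finitely generated module over it.
\end{theorem}

In the next theorem the quantum group is defined with the usual normalization $d_\alpha\in\{1,2,3\}$.

\begin{theorem}\label{thm:finite}
Let $G$ be a split, simple, simply connected group over a field $K$ whose characteristic is zero or good for $G$. Let $\zeta\in K^\times$ have odd order $\ell>1$, prime to $3$ if $G$ is of type $G_2$. Then \eqref{eq:fg} holds for every finite-dimensional Hopf algebra $D$ whose dual is a quotient Hopf algebra of $O_{K,\zeta}(G)$. The same is true for every reductive group satisfying {\rm(a)} and {\rm(b)}.
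\end{theorem}

\begin{remark}
{\rm
Integrable modules separate the elements of $U$. Hence $O\to D^*$ is surjective for every finite-dimensional Hopf subalgebra $D$ of $U$, and Theorem \ref{thm:finite} applies to $D$. In particular it applies to the Frobenius--Lusztig kernels of \cite{Dr} for all $r$.
}
\end{remark}

\subsection{}
We prove Theorem \ref{thm:main}. The classical input is the following statement \cite[Theorem 1.1]{TK}: if $A'$ is a finitely generated commutative $G$-algebra, then $\RH^\bullet(G,A')$ is a finitely generated $K$-algebra. Applied to a square-zero extension $A'\oplus M'$, it also shows that $\RH^\bullet(G,M')$ is finitely generated over $\RH^\bullet(G,A')$ for every finitely generated $A'$-module $M'$ with a compatible action of $G$.

Take $A'=\Sigma\otimes A$, and put
\[
R=\bigoplus_{i\geqq0}\RH^{2i}(G,\Sigma\otimes A),
\]
graded by total degree. This is a finitely generated commutative algebra concentrated in even degrees, and $\RH^\bullet(G,\Sigma\otimes A)$ is a finite $R$-module.

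For a bounded below complex $M$ in $\CC_A$, let $\CK(M)^\flat$ denote the total complex, and let
\[
\mathbf H(M)=\RH^\bullet(G,\CK(M)^\flat)
\]
be its hypercohomology. The cup product on Hochschild cochains of $G$ makes $\mathbf H(M)$ a graded $R$-module. Each functor $M\mapsto\CK^j(M)^\flat$ is exact. So $\mathbf H$ is a functor from the derived category $\mathrm D^+(\CC_A)$ to graded $R$-modules. It commutes with shifts, and no signs arise because $R$ is even.

\begin{lemma}\label{lem:H}
There is an isomorphism of graded vector spaces
\[
\mathbf H(M)\cong\bigoplus_i\Hom_{\mathrm D^+(\CC_A)}(A,M[i]),
\]
natural in $M\in\mathrm D^+(\CC_A)$ and compatible with shifts.
\end{lemma}
\begin{proof}
We may assume that $M$ is a bounded below complex of injective objects. Its terms are injective in $\CC$. By Proposition \ref{prop:K}, the natural map $(M^\Gu)^{[1]}\to\CK(M)$ is a quasi-isomorphism. Applying $\flat$ and using Proposition \ref{prop:flat}, we obtain a natural quasi-isomorphism
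\[
M^\Gu\to\CK(M)^\flat
\]
of complexes of $G$-modules. The terms of $M^\Gu$ are injective $G$-modules. Hence $\mathbf H(M)$ is the cohomology of $(M^\Gu)^G=\Hom_{\CC_A}(A,M)$.
\end{proof}

Lemma \ref{lem:H} gives an action of $R$ on $\RH^\bullet(G_\zeta,M)$. We identify this action by Yoneda's lemma. For $r\in R$ put
\[
\psi(r)=r\cdot1\in\RH^\bullet(G_\zeta,A).
\]
An element $m\in\RH^i(G_\zeta,M)$ is a morphism $A\to M[i]$, and $m=\mathbf H(m)(1)$. As $\mathbf H(m)$ is $R$-linear, we have
\begin{equation}\label{eq:Yoneda}
r\cdot m=\mathbf H(m)(\psi(r))=m\circ\psi(r).
\end{equation}
Since $R$ is commutative, it follows that $\psi:R\to\RH^\bullet(G_\zeta,A)$ is an algebra homomorphism.

Now let $M\in\CC_A$ be finitely generated over $A$. There is a first quadrant spectral sequence of $R$-modules
\[
\RH^i\bigl(G,\RH^j(\CK(M)^\flat)\bigr)\Longrightarrow\mathbf H^{i+j}(M).
\]
Its second page is a finitely generated $R$-module, by Proposition \ref{prop:finite} and the theorem of Touz\'e and van der Kallen. The limit page is a subquotient of it, and is also finitely generated. The filtration of the abutment is finite in each degree, so $\mathbf H(M)$ is finitely generated over $R$.

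By \eqref{eq:Yoneda}, $\RH^\bullet(G_\zeta,M)$ is thus a finitely generated module over the finitely generated subalgebra $\psi(R)$ of $\RH^\bullet(G_\zeta,A)$. Taking $M=A$, we see that $\RH^\bullet(G_\zeta,A)$ is a finitely generated algebra. This proves Theorem \ref{thm:main}.

\subsection{}
We prove Theorem \ref{thm:finite}, first under the assumptions (a) and (b).

The image of $\overline O$ in $D^*$ is the coordinate algebra of a finite subgroup scheme $\Gamma$ of $G$. Let $A\subset\overline O$ be the coordinate algebra of $\Gamma\backslash G$, and put $A^+=A\cap\ker\varepsilon$. The algebra $A$ is finitely generated and stable under right translations. Moreover $\overline O$ is finite and faithfully flat over $A$, and $A^+\overline O$ is the ideal of $\Gamma$. By Lemma \ref{lem:O}, $O$ is finite and faithfully flat over the central right coideal subalgebra $A$. Hence $O/A^+O$ is a finite-dimensional Hopf algebra. It maps onto $D^*$, so its dual $\widetilde D$ contains $D$ as a Hopf subalgebra.

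By Takeuchi's theorem \cite[Theorem 1]{Tak}, faithful flatness implies that $M\mapsto M/A^+M$ is an equivalence from $\CC_A$ to the category of right $O/A^+O$-comodules, that is, of $\widetilde D$-modules. It sends $A$ to $K$. Its inverse sends $V$ to the cotensor product $V\mathbin\square O\subset V\otimes O$. If $V$ is finite-dimensional, this is a finitely generated $A$-module. Therefore
\[
\RH^\bullet(\widetilde D,V)=\RH^\bullet(G_\zeta,V\mathbin\square O),
\]
compatibly with Yoneda products. Theorem \ref{thm:main} gives \eqref{eq:fg} for $\widetilde D$.

The algebra $\widetilde D$ is free over $D$ by the Nichols--Zoeller theorem \cite{NZ}. For a finite-dimensional $D$-module $V$, Shapiro's lemma gives an isomorphism
\[
\RH^\bullet(D,V)\cong\RH^\bullet(\widetilde D,\Hom_D(\widetilde D,V))
\]
of $\RH^\bullet(\widetilde D,K)$-modules, where the action on the left is through restriction. So $\RH^\bullet(D,V)$ is finite over the image of $\RH^\bullet(\widetilde D,K)$ in $\RH^\bullet(D,K)$. This applies to $V=K$ as well, and \eqref{eq:fg} follows for $D$.

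\subsection{}
It remains to treat a simple, simply connected group $G$ as in Theorem \ref{thm:finite}. We choose a reductive group $G'$ with derived group $G$ which satisfies (a) and (b).

The tensor category $\CC$ depends only on the root datum and on the scalars $\zeta^{d_\alpha}$. We may therefore multiply the invariant form by a power $n$ of $2$, provided that we replace $\zeta$ by the $\ell$-th root of unity whose $n$-th power is $\zeta$.

If $G$ is not of type $A$ or $E_6$, take $G'=G$. The index of the root lattice in $X$ is a power of $2$, so such a rescaling makes the form integral on $X$. The only primes which can then divide $[Y:X]$ or $d_\alpha$ are $2$, and $3$ in type $G_2$. Thus (a) holds. Condition (b) holds in good characteristic by \cite[I.5.3]{SS}.

If $G=SL_n$, take $G'=GL_n$ with the standard form on $\BZ^n$ and the natural representation. Then (a) and (b) hold in every characteristic.

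If $G$ is of type $E_6$, let $G'$ be the Levi subgroup with derived group $G$ in the simply connected group of type $E_7$. The two types have the same good primes. The group $G'$ inherits (a) from $E_7$. It also inherits (b), because its Lie algebra is orthogonal to the remaining root spaces.

In each case the character lattice $X'$ of $G'$ maps onto $X$. A finite-dimensional integrable module for $G$ is a direct sum of submodules whose weights lie in a single coset of the root lattice. Lifting these cosets to $X'$ turns it into an integrable module for $G'$. Hence restriction maps the quantized coordinate algebra of $G'$ onto that of $G$. Every finite quantum subgroup for $G$ is therefore one for $G'$, and the preceding subsection applies. This finishes the proof of Theorem \ref{thm:finite}.

\end{document}
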